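\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\WW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\Sch}{\mathsf S}
\newcommand{\vre}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Random walks on strata and generic directions]{Random walks on strata and generic directions in nonlinear Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An iterated function system on the line induces a random walk on each stratum of translation surfaces. We show that if the system is not projective, then all stationary measures of this walk are combinations of affine measures. The hypothesis holds for an open and dense set of $C^3$ systems, and for every analytic system that is not conjugate to a M\"obius one. As a consequence, for every Gibbs measure on the limit set and \emph{every} translation surface, almost every direction gives a Teichm\"uller geodesic that equidistributes in the orbit closure of the surface. There is no restriction on the genus, the orbit closure or the dimension of the measure. The proof uses an entropy argument in place of the exponential drift.
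\end{abstract}
\maketitle

\section{Overview}

Simmons and Weiss \cite{SW} proved that almost every point of a self-similar fractal is of generic type, meaning that the diagonal orbit it determines in the space of lattices is equidistributed. Their route was a classification of the stationary measures of a random walk with upper triangular steps. For fractals in the line, theirs is a theorem about directions on a flat torus. This paper proves results of both kinds for translation surfaces of higher genus and for nonlinear Cantor sets. We begin with simplified versions of the two main theorems.

Let $\HH$ be a stratum of translation surfaces of area one and genus at least two. It carries an action of $G=\mathrm{SL}_2(\R)$, and we write
\[
a_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\quad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\quad
r_\theta=\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix}.
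\]
By \cite{EM,EMM}, each orbit closure $\MM$ supports a canonical \emph{affine} probability measure $\nu_\MM$. We call $z\in\HH$ \emph{generic} if $\frac1T\int_0^T\delta_{a_tz}\,dt\to\nu_{\overline{Gz}}$ as $T\to\infty$.

A \emph{Cantor system} is a finite family $\Phi=(\phi_i)_{i\in E}$ of at least two $C^3$ maps $[0,1]\to[0,1]$ with $0<\phi_i'<1$ and disjoint images. Let $K$ be its limit set, and let $\Sch f=f'''/f'-\frac32(f''/f')^2$ be the Schwarzian derivative. We call $\Phi$ \emph{projective} if there is a $C^3$ coordinate on $[0,1]$ in which every $\phi_i$ has zero Schwarzian derivative at all points of $K$.

\begin{thm}\label{thm:walk}
Let $\Phi$ be a non-projective Cantor system equipped with a Gibbs measure. Consider the random walk on $\HH$ obtained by zooming in on a random point of $K$ (see \S\ref{sec:main}). Every stationary measure of this walk is a convex combination of affine measures. For every $x\in\HH$, almost every trajectory starting at $x$ is equidistributed with respect to $\nu_{\overline{Gx}}$.
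\end{thm}

\begin{thm}\label{thm:directions}
Let $K$ be the limit set of a non-projective Cantor system. Let $\mu$ be a Gibbs measure on $K$, or the Hausdorff measure of $K$ in its dimension. Then for every $x\in\HH$ and $\mu$-a.e.\ $\theta$, the surfaces $r_\theta x$ and $u_\theta x$ are generic.
\end{thm}

Non-projective systems are open and dense in the $C^3$ topology. An analytic system is projective only if it is analytically conjugate to a system of M\"obius maps. Since $x$ is arbitrary, Theorem \ref{thm:directions} applies to the billiard in any rational polygon of genus at least two.

For Lebesgue measure, the conclusion of Theorem \ref{thm:directions} is the theorem of Chaika and Eskin \cite{CE}. For fractal measures, Veech \cite{Ve} and Minsky and Weiss \cite{MW} proved recurrence of the geodesic, and hence unique ergodicity of almost every direction. We know of no earlier equidistribution theorem for fractal measures that holds on all translation surfaces. In the homogeneous setting, \cite{SW} has been made effective by B\'enard, He and Zhang \cite{BHZ}. Shao \cite{Sh} extended their work to smooth images of self-similar measures and asked about nonlinear repellers.

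With Lebesgue measure, the limit measures that arise are automatically invariant under $U=\{u_s\}$, so the theorem of Eskin and Mirzakhani \cite{EM} applies. With a fractal measure, this invariance is the main difficulty. The exponential drift of Benoist and Quint \cite{BQ}, on which \cite{SW} rests, and its descendants \cite{EM,BRH,BEFRH} produce invariance in a direction along which nearby points separate. On a stratum this need not be the direction of $U$.

We argue differently. In a stationary process of finite entropy, the next $n$ symbols share only $o(n)$ bits with the past. One future can therefore be attached to two different pasts. The future determines the vertical foliation, while the two pasts see the Cantor set in coordinates that are not projectively related. Comparing them gives a relation in period coordinates. To it we apply the idea behind the Darmois--Skitovich theorem \cite{KLR}: if $\xi$ and $\xi+\theta$ are both independent of $\theta$, then the law of $\xi$ is invariant under some translations. This yields directions along which the measure has full dimension, and the Schwarzian derivative forces their span to contain the direction of $U$. The asymptotic independence we use is a relative of the product structure of \cite{BPS}, and the multiscale entropy estimates follow the ideas of \cite{Ho,HS}.

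Some hypothesis on $\Phi$ is necessary. The sets of numbers with bounded partial quotients discussed in \cite{SW} are generated by M\"obius maps, and as slopes they give bounded geodesics on square-tiled surfaces. However, our hypothesis also excludes self-similar sets. We expect Theorem \ref{thm:directions} to hold for the middle thirds set, but we do not prove this. We also obtain no rate of convergence.

Part 1 treats the random walk. Part 2 derives the statements about directions, and uses from Part 1 only \S\ref{sec:main} and Lemma \ref{lem:rec}.

\part{Random walks on strata}

\section{Main results -- Stationary measures and random walks}\label{sec:main}

Fix a Cantor system $\Phi$, and a $C^3$ map $h:[0,1]\to\R$ with $h'>0$, $h(0)=0$ and $h'(0)=1$. In Part 2, $h$ will be the identity or $\tan$. The letters $c,C$ denote positive constants that may change from line to line.

For a word $v=i_1\cdots i_n$, put $\phi_v=\phi_{i_1}\circ\cdots\circ\phi_{i_n}$, and let $\delta(v)$ be the length of $\phi_v([0,1])$. By bounded distortion, $\phi_v'\asymp\delta(v)$. Let $B=E^{\mathbb N}$, with shift $T$, cylinders $[v]$, and coding map $\pi(b)=\lim\phi_{b_1^n}(0)$, where $b_1^n=b_1\cdots b_n$. Let $\WW$ be the compact space of finite and left-infinite words, in which words are close if they have a long common suffix.

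Fix the shift-invariant Gibbs measure $m$ on $B$ of a H\"older potential. It extends to an ergodic measure on $E^\Z$. Let $m^-$ be the law of the past, and for $w\in\WW$ let $m_w$ be the conditional law of the sequence following $w$. We use three standard facts \cite{Bo}:
\begin{itemize}
\item $w\mapsto m_w[v]$ is continuous;
\item $m_w\le Cm$;
\item the conditional probability of a letter, given any word preceding it or any word following it, is at least a constant $p_0>0$.
\end{itemize}

For finite $w$, let $f_w$ be the map $h\circ\phi_w$, normalized by an affine map so that $f_w(0)=0$ and $f_w'(0)=1$. The chain rule
\begin{equation}\label{eq:chain}
\Sch(f\circ\phi)=(\Sch f\circ\phi)\,(\phi')^2+\Sch\phi
\end{equation}
and its analogue for $f''/f'$ show that $\|f_w-f_{w'}\|_{C^3}\le Ce^{-ck}$ when $w,w'$ have a common suffix of length $k$. Thus $w\mapsto f_w$ extends continuously to $\WW$. For infinite $w$ these are the limit geometries of Sullivan \cite{Su}, and they do not depend on $h$.

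For $w\in\WW$ and a finite word $v$, define $\beta$, $\tau$ and $g$ by
\[
f_w\circ\phi_v=\beta(w,v)+e^{-2\tau(w,v)}f_{wv},\qquad g(w,v)=a_{\tau(w,v)}u_{\beta(w,v)}.
\]
Then $\beta$ is bounded, $e^{-2\tau(w,v)}\asymp\delta(v)$, and $g(w,vv')=g(wv,v')g(w,v)$. Moreover,
\begin{equation}\label{eq:zoom}
a_{\tau(w,v)}\,u_{f_w(\pi(vb))}=u_{f_{wv}(\pi(b))}\,g(w,v)\qquad(b\in B).
\end{equation}
By the ergodic theorem, $\tau(w,b_1^n)/n$ converges $m$-a.e.\ to a constant $\chi>0$.

Our random walk is the Markov chain on $\WW\times\HH$ that moves from $(w,z)$ to $(wi,g(w,i)z)$ with probability $m_w[i]$. Let $Q$ be its transition operator. A measure $\nu$ is \emph{stationary} if $Q\nu=\nu$. Since $m_w\le Cm$ and $m$ is ergodic, a stationary probability measure projects to $m^-$. We let $G$ act on $\WW\times\HH$ through the second factor.

\begin{thm}\label{thm:main}
Suppose that $\Phi$ is not projective.
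\begin{itemize}
\item[(i)] Every stationary probability measure has the form $m^-\otimes\sum_\NN c_\NN\nu_\NN$, where the $\nu_\NN$ are affine measures.
\item[(ii)] For every $(w,x)\in\WW\times\HH$ and $m_w$-a.e.\ $b$, the trajectory
\[
(w_n,z_n)=(wb_1^n,\ g(w,b_1^n)x)
\]
is equidistributed with respect to $m^-\otimes\nu_{\overline{Gx}}$.
\end{itemize}
\end{thm}

This contains Theorem \ref{thm:walk}. The hypothesis is used in the following form.

\begin{lem}\label{lem:proj}
$\Phi$ is projective if and only if the functions $\Sch f_w|_K$, for $w$ infinite, all coincide.
\end{lem}

\begin{proof}
By \eqref{eq:chain}, the Schwarzian derivative of $\phi_i$ vanishes on $K$ in the coordinate $\psi$ if and only if $\Sch(\psi\circ\phi_i)=\Sch\psi$ on $K$. If the functions coincide, then $\psi=f_w$ has this property, since $\Sch(f_w\circ\phi_i)=\Sch f_{wi}$. Conversely, if $\psi$ has it for all $i$, then $\Sch(\psi\circ\phi_v)=\Sch\psi$ on $K$ for all $v$. Letting $v$ run over the suffixes of $w$ gives $\Sch f_w=\Sch\psi$ on $K$.
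\end{proof}

We rely on three results about strata. Let $S$ be the underlying surface, $\Sigma$ its singular set, and $\ell(z)$ the length of the shortest saddle connection on $z$. The sets $\{\ell\ge\vre\}$ are compact.

\begin{thm}[\cite{EM,EMM}]\label{thm:EM}
Every ergodic probability measure for the group $\{a_tu_s\}$ is the affine measure $\nu_\NN$ of an affine invariant submanifold $\NN=\operatorname{supp}\nu_\NN$. There are countably many of these, and every $G$-orbit closure is one of them.
\end{thm}

In period coordinates, the cone $\R_+\NN$ is locally a finite union of subspaces $V\times V$ of equal dimension, with $V\subseteq H^1(S,\Sigma;\R)$. On these, $\nu_\NN$ comes from Lebesgue measure. By the Mautner phenomenon, $\nu_\NN$ is $U$-ergodic.

\begin{thm}[{\cite[\S2]{Fo}}]\label{thm:Forni}
There is a continuous function $\Lambda:\HH\to[0,1)$ with the following property. If $\eta\in H^1(S;\R)$ is symplectically orthogonal to the real and imaginary parts of the one-form of $z$, then its Hodge norm satisfies $|\frac{d}{dt}\log\|\eta\|_{a_tz}|\le\Lambda(a_tz)$.
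\end{thm}

\begin{thm}[{\cite[Theorem 9.1 in the arXiv version]{MW}}]\label{thm:MW}
Let $\lambda$ be a probability measure on an interval $J$ such that
\begin{equation}\label{eq:decay}
C_0^{-1}\vre^{1/\alpha}\le\frac{\lambda(B(s,\vre r))}{\lambda(B(s,r))}\le C_0\vre^\alpha
\end{equation}
whenever $s\in\operatorname{supp}\lambda$, $0<\vre<1$ and $0<r\le10|J|$. There are $\rho_0,C_1,\gamma_0>0$, depending only on $C_0,\alpha,\HH$, such that the following holds. If $\rho\le\rho_0$ and every saddle connection of $z$ has length at least $\rho$ on $u_sz$ for some $s\in J$, then $\lambda\{s:\ell(u_sz)<\vre\}\le C_1(\vre/\rho)^{\gamma_0}$ for all $\vre>0$.
\end{thm}

The measures $\lambda_w=(f_w\circ\pi)_*m_w$ on $J=f_w([0,1])$ satisfy \eqref{eq:decay} with uniform constants. Indeed, the images of the $\phi_i$ are disjoint, and each subcylinder of the next generation carries a proportion between $p_0$ and $1-p_0$ of its parent.

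\section{Recurrence and Lyapunov exponents}

We will use the following law of large numbers for martingales. If $\xi_n$ is a function of $b_1^{n+k}$, with $k$ fixed and $\sup_n\E\xi_n^2<\infty$, then $\frac1N\sum_{n<N}(\xi_n-\E[\xi_n|b_1^n])\to0$ almost surely.

\begin{lem}\label{lem:rec}
There is $\gamma>0$ such that $\int\ell^{-\gamma}d\nu<\infty$ for every stationary probability measure $\nu$. For every starting point, almost surely, the empirical measures of $(w_n,z_n)$ are tight, their limit points are stationary, and for all $\varphi\in C_c(\WW\times\HH\times B)$,
\begin{equation}\label{eq:breiman}
\frac1N\sum_{n<N}\Big(\varphi(w_n,z_n,T^nb)-\int\varphi(w_n,z_n,b')\,dm_{w_n}(b')\Big)\to0.
\end{equation}
\end{lem}

\begin{proof}
Take $\gamma<\gamma_0$ and put $\Upsilon=\ell^{-\gamma}$. A saddle connection of $z$ with holonomy $(x,y)$ has horizontal component $e^t(x+sy)$ on $a_tu_sz$. This is at least $ce^t\ell(z)$ in absolute value for some $s\in f_w([0,1])$. Since $a_tu_s=u_{e^{2t}s}a_t$, Theorem \ref{thm:MW} gives
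\[
\int\Upsilon(a_tu_sz)\,d\lambda_w(s)\le C(e^{-\gamma t}\Upsilon(z)+1).
\]
By \eqref{eq:zoom}, $\Upsilon(g(w,b_1^k)z)\le C\sum_t\Upsilon(a_tu_sz)$, where $s=f_w(\pi(b))$ and $t$ runs over the integers in $[ck,Ck]$. Hence $Q^k\Upsilon\le\frac12\Upsilon+C$ for some $k$. Iterating this and integrating $\min(\Upsilon,R)$ against $\nu$ proves the first claim.

It also follows that $\E\Upsilon(z_n)$ is bounded, and that $Q^k\Upsilon^{1/2}\le2^{-1/2}\Upsilon^{1/2}+C$. By the law of large numbers, the averages of $\Upsilon(z_n)^{1/2}$ are almost surely bounded, which gives tightness. The same law gives \eqref{eq:breiman} when $\varphi$ depends on finitely many letters of $b$, and hence in general. Stationarity of the limit points follows from \eqref{eq:breiman}.
\end{proof}

We now fix coordinates. For each of the finitely many combinatorial types $\Delta$ of triangulations of $(S,\Sigma)$, identify $H^1(S,\Sigma;\Z)$ with $\Z^d$. The intersection form becomes a possibly degenerate alternating form $\langle\cdot,\cdot\rangle$ on $\R^d$, depending on $\Delta$. The pairs $(X,Y)\in\R^d\times\R^d$ for which all triangles are positively oriented form an open set $\Omega_\Delta$, which is a period chart. In it the area is $\langle X,Y\rangle$, and
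\[
u_s(X,Y)=(X+sY,Y),\qquad a_t(X,Y)=(e^tX,e^{-t}Y).
\]
Choosing measurably a Delaunay triangulation of each $z\in\HH$, we obtain coordinates $(\Delta,X,Y)$ for $z$. On $\{\ell\ge\vre\}$ they range over compact subsets of the $\Omega_\Delta$. The coordinates of $gz$ are obtained from those of $z$ by applying $g$, and then a matrix $A(g,z)\in\mathrm{GL}_d(\Z)$ to both components.

Let $\operatorname{dist}$ be the metric of \cite{AGY} on the stratum of surfaces of all areas. It comes from the continuous norm $\|\eta\|_z=\sup|\eta(\varsigma)|/|\varsigma|$, the supremum being over saddle connections $\varsigma$. Directly from the definition,
\begin{equation}\label{eq:lip}
\operatorname{dist}(gz,gz')\le\|g\|^2\operatorname{dist}(z,z').
\end{equation}
Delaunay triangles have circumradius $O(1/\ell)$ \cite{MS} and sides at least $\ell$. So this norm and the Euclidean norm $|\cdot|$ of the chart agree up to a fixed power of $\ell$. Consequently, for bounded $g$,
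\begin{equation}\label{eq:temper}
\log\|A(g,z)^{\pm1}\|,\ \big|\log|X|\big|,\ \big|\log|Y|\big|\ \le\ C(1+|\log\ell(z)|).
\end{equation}

Until the end of \S\ref{sec:inv}, fix a stationary probability measure $\nu$. Let $(w_k,z_k)_{k\in\Z}$ be the corresponding stationary Markov process, with $w_k=\cdots b_{k-1}b_k$. Let $(\Delta_k,X_k,Y_k)$ be the coordinates of $z_k$, and let $A_k$ be the matrix of the step from $z_{k-1}$ to $z_k$. By Lemma \ref{lem:rec}, the quantities in \eqref{eq:temper} are integrable. Put
\[
X^*_k=X_k+f_{w_k}(\pi(b_{k+1}^\infty))\,Y_k.
\]

\begin{lem}\label{lem:exp}
Almost surely, the largest and smallest Lyapunov exponents of $A_n\cdots A_1$ are $\chi$ and $-\chi$, and both are simple. The line most contracted in forward time is $\R X_0^*$. The line most contracted in backward time is $\R Y_0$.
\end{lem}

\begin{proof}
Let $\tau_n=\tau(w_0,b_1^n)$. By \eqref{eq:zoom},
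\[
X_n^*=e^{\tau_n}A_n\cdots A_1X_0^*,\qquad Y_n=e^{-\tau_n}A_n\cdots A_1Y_0.
\]
Both vectors have size $e^{o(n)}$, so $X_0^*$ and $Y_0$ have exponents $-\chi$ and $\chi$. The same computation applies in backward time. The points $(X_n^*,Y_n)$ lie on one Teichm\"uller geodesic, at times $\tau_n$. By the ergodic theorem, this geodesic spends a positive proportion of its time in some compact set. By Theorem \ref{thm:Forni}, the other exponents on $H^1(S;\R)$ lie in $(-\chi,\chi)$. The remaining exponents come from the kernel of $H^1(S,\Sigma;\R)\to H^1(S;\R)$. There the cocycle acts through permutations of $\Sigma$, so they vanish.
\end{proof}

\section{Entropy estimates}

Entropy $H$ and mutual information $I$ are measured in bits. We write $[\xi]_k$ for the dyadic cube of side $2^{-k}$ containing $\xi$. Let $Z_k=(b_k,\Delta_k,A_k)$. The number of integer matrices of norm at most $R$ is polynomial in $R$, and $\E\log\|A_k\|<\infty$, so $H(Z_k)<\infty$. Define the \emph{past} to be the $\sigma$-algebra $\cP$ generated by $Z_{-\infty}^0$ and $Y_0$.

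\begin{lem}\label{lem:indep}
$I(Z_1^N;\cP)=o(N)$ and $I(Z_{-N}^0;Z_1^\infty)=o(N)$.
\end{lem}

\begin{proof}
In any stationary process of finite entropy, $H(Z_1^N)$ is $N$ times the entropy rate plus $o(N)$. This gives the second claim, and also $I(Z_1^N;Z_{-\infty}^0)=o(N)$.

It remains to account for $Y_0$, which we do by a form of the invariance principle \cite{Le}. By Lemma \ref{lem:exp}, the line $\R Y_0$ is a function of $Z_{-\infty}^0$. Hence, with $y_k=\log|Y_k|$, the difference $y_N-y_0$ is a function of $Z_{-\infty}^N$. Put
\[
H_\vre(y|\cA)=\int_0^1H(\lfloor y/\vre+t\rfloor\,|\,\cA)\,dt.
\]
This is finite for integrable $y$, and is unchanged when an $\cA$-measurable variable is added to $y$. By stationarity,
\[
H_\vre(y_0|Z_{-\infty}^N)=H_\vre(y_N|Z_{-\infty}^N)=H_\vre(y_0|Z_{-\infty}^0).
\]
As $\vre$ is arbitrary, $y_0$ and $Z_1^N$ are conditionally independent given $Z_{-\infty}^0$. The sign of $Y_0$ adds at most one bit.
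\end{proof}

The next lemma is the only place where non-projectivity is used.

\begin{lem}\label{lem:schwarz}
If $\Phi$ is not projective, then $y=\Sch f_{w_0}(\pi(b_1^\infty))$ is not almost surely equal to a function of $(\Delta_0,Z_1^\infty)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:proj}, some difference $\Sch f_w-\Sch f_{w'}$ has no zero on an interval $\phi_v([0,1])$. By \eqref{eq:chain}, $\Sch f_{wv}-\Sch f_{w'v}$ then has no zero on $[0,1]$. By continuity, there are words $v_1,v_2$ of a common length $k$ such that $|\Sch f_{wv_1}-\Sch f_{w'v_2}|\ge c$ for all $w,w'$. Using \eqref{eq:chain} again,
\[
|\Sch f_{wv_1v}-\Sch f_{w'v_2v}|\ge ce^{-C|v|}\qquad\text{for all }w,w',v.
\]
Condition on $b_1^\infty$, and reveal $w_0$ from right to left in blocks of length $k$. Let $J$ be an interval of length less than $ce^{-Cjk}$. At each of the first $j$ stages, one of the blocks $v_1,v_2$ is incompatible with $y\in J$. So $y\in J$ has conditional probability at most $(1-p_0^k)^j$. Therefore $H([y]_n|b_1^\infty)\ge cn-C$.

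On the other hand, $b_{-Cn}^\infty$ determines $[y]_n$ up to boundedly many possibilities. If $y$ were a function of $(\Delta_0,Z_1^\infty)$, we would get
\[
H([y]_n|b_1^\infty)\le I(Z_{-Cn}^0;Z_1^\infty)+O(1)=o(n),
\]
a contradiction.
\end{proof}

For the rest of this section, consider a sequence of probability spaces indexed by $n$. Each carries a random word $b$ of length $N=N(n)$, where $N/n\to\infty$. Let $\bar b$ be the shortest prefix of $b$ with $\delta(\bar b)\le2^{-n}$, and put
\[
\theta=\phi_b(0),\qquad\bar\theta=\phi_{\bar b}(0).
\]
For a $\sigma$-algebra $\cA$, consider the average relative entropy
\[
\cD(\cA)=\E\log_2\frac{\PP(b|\cA)}{m[b]}\ge0.
\]
We say that $b$ is \emph{almost free} of $\cA$ if $\cD(\cA)=o(n)$. The identity $\cD(\cA\vee\cA')=\cD(\cA)+I(b;\cA'|\cA)$ shows that this property survives three operations:
\begin{itemize}
\item making $\cA$ smaller;
\item adding to $\cA$ a variable with boundedly many values;
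\item conditioning on an event whose probability is bounded below.
\end{itemize}
Also, if $\mathcal B$ is an $\cA$-measurable set of words whose $m$-measure is always at most $2^{-t}$, then the standard entropy inequality gives
\begin{equation}\label{eq:rare}
\PP(b\in\mathcal B)\le(\cD(\cA)+1)/t.
\end{equation}

\begin{lem}\label{lem:DS}
Let $b$ be almost free of $\cA_1$ and of $\cA_2$. Let $\cG$ be a $\sigma$-algebra with $\sigma(\bar b)\subseteq\cG\subseteq\cA_i\vee\sigma(\bar b)$ for $i=1,2$. Let $\xi_i$ be bounded $\cA_i\vee\sigma(\bar b)$-measurable real variables, and let $\varrho$ be $\cG$-measurable with $2^{-o(n)}\le|\varrho|\le C$. If
\[
\xi_2=\xi_1+\varrho\theta+O(2^{-2n}),
\]
then $H([\xi_2]_{2n}\,|\,[\xi_2]_n,\cG)\ge n-o(n)$.
\end{lem}

\begin{proof}
Fix a large integer $L$. Choose $j$ such that $\delta(vy)\le2^{-L}\delta(v)$ for all words $v$ and all words $y$ of length $j$. Let $k$ run over the multiples of $L$ in $[n+o(n),2n-L]$. Let $v_k$ be the shortest prefix of $b$ with $|\varrho|\delta(v_k)\le2^{-k}$. We take the $o(n)$ term large enough that $v_k$ extends $\bar b$. Let $y_k$ consist of the $j$ letters following $v_k$.

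By the chain rule, $\cD(\cA_i)$ is the sum over $t$ of the average relative entropy of $\PP(b_{t+1}\in\cdot\,|\cA_i,b_1^t)$ with respect to the law of a letter under $m_{b_1^t}$. The lengths of the $v_k$ are stopping times, and each position belongs to $O_j(1)$ of the blocks $y_k$. Pinsker's inequality therefore gives the following, for all but $o(n)$ values of $k$. Condition on $\cG\vee\sigma(v_k)$, and let $\lambda_i$ be the conditional law of $\xi_i$. Outside an event of probability $o(1)$, the law of $(\xi_i,y_k)$ is within $o(1)$ in total variation of the product of $\lambda_i$ and the law of $j$ letters under $m_{v_k}$. Each word $y$ has $m_{v_k}[y]\ge p_0^j$. So the law of $\xi_i$ given $y_k=y$ is within $o(1)$ of $\lambda_i$, for $i=1,2$ and every $y$.

Call two laws \emph{$r$-close} if they can be coupled to within distance $r$ outside an event of probability $o(1)$. When $y_k=y$,
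\[
\xi_2=\xi_1+\varrho\,\phi_{v_ky}(0)+O(2^{-k-L}).
\]
Apply this to two words $y,y'$ with different first letters. We find that $\lambda_2$ is $O(2^{-k-L})$-close to its translate by
\[
s=\varrho\big(\phi_{v_ky}(0)-\phi_{v_ky'}(0)\big),\qquad|s|\asymp2^{-k}.
\]
Iterating, $\lambda_2$ is $O(2^{-k})$-close to the average of its translates by $s,2s,\dots,2^Ls$.

For this average, concavity gives $H([\xi]_k|[\xi]_{k-L})\ge L-O(1)$. This conditional entropy changes by $O(1)$ when $\xi$ is moved by $O(2^{-k})$, and by $o(1)$ when the law is changed by $o(1)$ in total variation. Hence
\[
H([\xi_2]_k\,|\,[\xi_2]_{k-L},\cG)\ge L-O(1)
\]
for all but $o(n)$ values of $k$, with $O(1)$ independent of $L$. Sum over $k$, and then let $L\to\infty$.
\end{proof}

\section{Invariance under the horocycle flow}\label{sec:inv}

\begin{prop}\label{prop:inv}
If $\Phi$ is not projective, then every stationary probability measure $\nu$ dominates a nonzero $U$-invariant measure.
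\end{prop}

\begin{proof}
\emph{Step 1: one future and two pasts.}
Put $F=(\Delta_0,Z_1^N)$. By Lemma \ref{lem:indep}, we can choose $N=N(n)$ with $N/n\to\infty$ so slowly that
\begin{equation}\label{eq:MI}
I(F;\cP)=o(n).
\end{equation}
By Lemma \ref{lem:exp}, the angle between $X_0^*$ and the most contracted singular direction of $A_N\cdots A_1$ almost surely decays exponentially in $N$. So $F$ determines the line $\R X_0^*$ to within $2^{-3n}$, with probability tending to $1$.

Take two copies of the process, conditionally independent given $F$. From now on the subscripts $1,2$ label the copies, and all data are at time zero. Thus we have $w_i,z_i,X_i,Y_i,\cP_i$, and we write $f_i=f_{w_i}$. The copies share the chart $\Delta_0$ and the word $b=b_1^N$. Define $\bar b,\theta,\bar\theta$ from $b$ as in the previous section.

The word $b$ is almost free of both
\[
\cA_i=\cP_1\vee\cP_2\vee\sigma(X_i),\qquad i=1,2.
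\]
Indeed, the Markov property gives $\PP(b|\cP_2,X_2)=m_{w_2}[b]\le Cm[b]$. Conditional independence gives $I(b;\cP_1|\cP_2,X_2)\le I(F;\cP_1)$, which is $o(n)$ by \eqref{eq:MI}. The case $i=1$ is symmetric.

The variable $y$ of Lemma \ref{lem:schwarz} is bounded. Its expected conditional variance given $F$ is at least that given $(\Delta_0,Z_1^\infty)$, which is positive. By symmetry of the two copies, for large $n$ there is therefore an event of probability at least $c$ on which:
\begin{itemize}
\item $\Sch f_1(\theta)\le\Sch f_2(\theta)-c$;
\item $z_1$ and $z_2$ lie in a fixed compact set;
\item the lines spanned by $X_1+f_1(\theta)Y_1$ and $X_2+f_2(\theta)Y_2$ make an angle $O(2^{-3n})$.
\end{itemize}
We condition on this event. We will shrink it twice more, always keeping its probability bounded below. These operations preserve almost freeness. They also ensure that the law $\nu_n$ of $(w_2,z_2)$ satisfies $\nu_n\le C\nu$.

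\medskip
\emph{Step 2: linearization.}
Since $\langle X_i,Y_i\rangle=1$, the two vectors spanning the above lines have norms bounded above and below. Hence $X_2=\Psi(\theta)+O(2^{-3n})$, where
\[
\Psi(t)=\frac{X_1+f_1(t)Y_1}{D(t)}-f_2(t)Y_2,\qquad D(t)=\langle X_1+f_1(t)Y_1,Y_2\rangle,
\]
and $|D|\asymp1$ near $\theta$.

Let $\omega=\langle Y_1,Y_2\rangle$. For a vector $X$, define
\begin{align*}
Y^\perp&=Y_1-\omega X-\langle X,Y_1\rangle Y_2,\\
q(t)&=\langle X,Y_1\rangle-\omega f_2(t),\qquad
\kappa(t)=q(t)-\frac{f_2'(t)}{f_1'(t)q(t)}.
\end{align*}
Take first $X=\Psi(t)$. Pairing the definition of $\Psi$ with $Y_1$ gives $1/D=q$. Differentiating, we obtain
\begin{equation}\label{eq:deriv}
\Psi'=f_1'q\,\big(Y_1-\omega(\Psi+f_2Y_2)\big)-f_2'Y_2=f_1'q\,(Y^\perp+\kappa Y_2).
\end{equation}

Let $\cG_0=\cP_1\vee\cP_2\vee\sigma([X_2]_n)$. Choose a $\cG_0$-measurable vector $\bar X=X_2+O(2^{-n})$ with $\langle\bar X,Y_2\rangle=1$. From now on $Y^\perp$ and the functions $q,\kappa$ are computed with $X=\bar X$, so they are $\cG_0$-measurable. Put
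\[
\zeta=Y^\perp+\kappa(\bar\theta)Y_2.
\]
Since $|\theta-\bar\theta|\le2^{-n}$, Taylor's formula and \eqref{eq:deriv} give
\begin{equation}\label{eq:linear}
X_2=\Psi(\bar\theta)+f_1'(\bar\theta)q(\bar\theta)\,(\theta-\bar\theta)\,\zeta+O(2^{-2n}),
\end{equation}
with $|f_1'(\bar\theta)q(\bar\theta)|\asymp1$. We have $\langle\bar X,Y^\perp\rangle=0$ and $\langle\bar X,Y_2\rangle=1$. So if $Y^\perp\ne0$, its angle with $\R Y_2$ is bounded below. In particular $|\zeta|\asymp|Y^\perp|+|\kappa(\bar\theta)|$.

\medskip
\emph{Step 3: the coefficient $\kappa$ varies.}
For a suitable $c$ and all large $n$, the point $\bar\theta$ lies in the $\cG_0$-measurable set
\[
\Theta=\{t\in[0,1]:\ \Sch f_1(t)\le\Sch f_2(t)-c,\ |q(t)|\ge c\}.
\]
We claim that $\kappa'$ and $\kappa''$ have no common zero in $\Theta$. Use $f_2(t)$ as the variable, with derivatives denoted by dots. Let $p=f_2'/f_1'$, the reciprocal of the derivative of $\psi=f_1\circ f_2^{-1}$. Then
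\[
\Sch\psi=\frac{\dot p^2-2p\ddot p}{2p^2},\qquad p=q^2-q\kappa,\qquad\dot q=-\omega.
\]
At a point where $\dot\kappa=\ddot\kappa=0$, we get $\dot p=-\omega(2q-\kappa)$ and $\ddot p=2\omega^2$. Therefore
\[
\Sch\psi=\frac{\omega^2\kappa^2}{2p^2}\ge0.
\]
But \eqref{eq:chain} shows that $\Sch\psi<0$ on $f_2(\Theta)$. This proves the claim.

The parameters $w_1,w_2,\omega,\langle\bar X,Y_1\rangle$ range over a compact set. So $\Theta$ is covered by boundedly many intervals, on each of which $|\kappa'|\ge c$ or $|\kappa''|\ge c$. For any $y\in\R$, the set $\{t\in\Theta:|\kappa(t)-y|\le\eta\}$ is thus covered by boundedly many intervals of length $O(\eta^{1/2})$. For $\eta\ge2^{-n}$, the words $b$ for which $\bar\theta$ lies in this set have $m$-measure $O(\eta^c)$. By \eqref{eq:rare} we conclude:
\begin{equation}\label{eq:nonconc}
|\kappa(\bar\theta)-y|\ge2^{-o(n)}\quad\text{with probability tending to }1,
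\end{equation}
whenever $y$ is measurable with respect to some $\cA\supseteq\cG_0$ of which $b$ is almost free.

Take $y=0$ and shrink our event. We may then assume that $|\kappa(\bar\theta)|\ge2^{-\vre_nn}$, where $\vre_n\to0$ and $\vre_nn\to\infty$. Shrinking once more and passing to a subsequence, we may assume that one of the following always holds:
\[
\text{(A)}\ \ |Y^\perp|\le2^{-2\vre_nn};\qquad\qquad\text{(B)}\ \ |Y^\perp|>2^{-2\vre_nn}.
\]

\medskip
\emph{Step 4: full entropy along the horocycle.}
Write $x=[X_2]_{2n}$. For a vector or subspace $V$, let $x_V$ be the dyadic cube of side $2^{-2n}$ containing the orthogonal projection of $X_2$ along $V$.

Apply Lemma \ref{lem:DS} with $\cG=\cG_0\vee\sigma(\bar b,x_\zeta)$ and $\xi_2=X_2\cdot\zeta/|\zeta|$. The relation required in the lemma is the component of \eqref{eq:linear} along $\zeta$, with $\varrho=f_1'(\bar\theta)q(\bar\theta)|\zeta|$. Clearly $\cG\subseteq\cA_2\vee\sigma(\bar b)$. By \eqref{eq:linear}, the vector $\Psi(\bar\theta)$ determines $[X_2]_n$ up to boundedly many possibilities, and then likewise $x_\zeta$. So after adding to $\cA_1$ a variable with boundedly many values, we also have $\cG\subseteq\cA_1\vee\sigma(\bar b)$. The lemma gives
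\begin{equation}\label{eq:sat}
H(x\,|\,x_\zeta,\cG_0,\bar b)\ge n-o(n).
\end{equation}
In case (A), the angle between $\R\zeta$ and $\R Y_2$ tends to zero uniformly, and \eqref{eq:sat} is all we need.

In case (B), let $b'$ be a copy of $b$, conditionally independent given $\cA_2$. Define $\bar b',\bar\theta',\zeta'$ from it. The word $b$ is almost free of $\cA_2\vee\sigma(b')$. By \eqref{eq:nonconc} with $y=\kappa(\bar\theta')$, the angle between $\R\zeta$ and $\R\zeta'$ is at least $2^{-o(n)}$, with probability tending to $1$. Both lines lie in the plane $\Pi$ spanned by $Y^\perp$ and $Y_2$.

Let $\cG_1=\cG_0\vee\sigma(\bar b,\bar b')$. We have
\[
I(X_2;\bar b'|\cG_0,\bar b)\le I(X_2;\bar b'|\cG_0)\le\cD(\cA_2)=o(n).
\]
So \eqref{eq:sat} remains true when we condition on $\cG_1$, and by symmetry it holds for $\zeta'$ too. In the next display, all entropies are conditioned on $\cG_1$ and errors $O(1)$ are omitted:
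\begin{align*}
H(x|x_\Pi)&=H(x|x_\zeta)+H(x_\zeta|x_\Pi)\ \ge\ H(x|x_\zeta)+H(x_\zeta|x_{\zeta'})\\
&=H(x|x_\zeta)+H(x|x_{\zeta'})-H(x|x_\zeta,x_{\zeta'}).
\end{align*}
The last term is $o(n)$, by the bound on the angle and because $\cG_1$ contains $[X_2]_n$. Hence $H(x|x_\Pi,\cG_1)\ge2n-o(n)$. Since $H(x_{Y_2}|x_\Pi,\cG_1)\le n+O(1)$, we obtain
\[
H(x\,|\,x_{Y_2},\cG_1)\ge n-o(n).
\]

In both cases we have found a $\sigma$-algebra $\cG\supseteq\cP_2$ and a $\cG$-measurable unit vector $\hat\zeta$ with three properties:
\begin{itemize}
\item the angle between $\R\hat\zeta$ and $\R Y_2$ tends to zero uniformly;
\item $\cG$ determines the projection of $X_2$ along $\hat\zeta$ up to $O(2^{-2n})$;
\item $\xi=X_2\cdot\hat\zeta$ satisfies $H([\xi]_{2n}|[\xi]_n,\cG)\ge n-o(n)$.
\end{itemize}

\medskip
\emph{Step 5: from entropy to invariance.}
Each binary digit of $\xi$ carries at most one bit. By the third property and Pinsker's inequality, we can let $L\to\infty$ slowly with $n$ so that all but $o(n)$ integers $k\in[n+L,2n-L]$ are \emph{good} in the following sense. The law of $[\xi]_{k+L}$ given $[\xi]_{k-L}$ and $\cG$ is, on average, within $o(1)$ of uniform.

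For good $k$, the law of $[\xi]_{k+L}$ given $\cG$ changes by $o(1)$ on average under $\cG$-measurable shifts of size $O(2^{-k})$. Recall that $\cG$ determines $w_2$, $\Delta_0$ and $Y_2$, and that $u_s$ translates $X_2$ by $sY_2$. So for every bounded function $s(w)$ there is a coupling $(w,z),(w,z')$ of $\nu_n$ with itself such that
\begin{equation}\label{eq:couple}
\operatorname{dist}(z',\,u_{s(w)2^{-k}}z)=o(2^{-k})
\end{equation}
outside an event of probability $o(1)$. The errors are uniform in good $k$, and depend on $s$ only through its bound.

Fix $s_0\in\R$. For a word $v$, put $k(v)=\lfloor-\log_2\delta(v)\rfloor$. If $k=k(v)$ is good, apply \eqref{eq:couple} with $s(w)=s_02^ke^{-2\tau(w,v)}$. Since $\|g(w,v)\|^2\le C2^k$, the bound \eqref{eq:lip} gives
\[
\operatorname{dist}\big(g(w,v)z',\,u_{s_0}g(w,v)z\big)=o(1).
\]
The measure $Q^j\nu_n$ is the sum, over words $v$ of length $j$, of the images of $m_w[v]\,d\nu_n(w,z)$ under $(w,z)\mapsto(wv,g(w,v)z)$. Here $m_w[v]\le Cm[v]$.

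Let $\bar\nu_n$ be the average of $Q^j\nu_n$ over the integers $j$ with $\frac54n\le2\chi j/\log2\le\frac74n$. For these $j$, the ergodic theorem gives $k(b_1^j)\in[n+L,2n-L]$ with $m$-probability tending to $1$. Along a given $b$, each $k$ arises from boundedly many $j$. So the average probability that $k(b_1^j)$ is not good tends to zero. It follows that
\[
\int(\varphi\circ u_{s_0}-\varphi)\,d\bar\nu_n\to0\qquad\text{for all }\varphi\in C_c(\WW\times\HH).
\]
Since $\nu$ is stationary, $\bar\nu_n\le C\nu$. Any limit point of $(\bar\nu_n)$ is therefore a $U$-invariant probability measure bounded by $C\nu$.
\end{proof}

\section{Classification and equidistribution}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Let $\nu$ be a stationary probability measure. The supremum of two $U$-invariant measures is $U$-invariant, so there is a largest $U$-invariant measure $\lambda\le\nu$. The steps $g(w,i)$ normalize $U$, and their probabilities depend only on $w$. Hence $Q\lambda\le\nu$ is $U$-invariant, and so $Q\lambda\le\lambda$. The masses agree, so $Q\lambda=\lambda$. Then $\nu-\lambda$ is stationary, and by Proposition \ref{prop:inv} and maximality it is zero.

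Write $\nu=\int\delta_w\otimes\nu_w\,dm^-(w)$. Almost every $\nu_w$ is $U$-invariant, and stationarity says that $\nu_{wi}=a_{\tau(w,i)}\nu_w$. For $b\in E^\Z$ with past $w$ and future $b^+$, put
\[
\tilde\nu_b=a_{-\frac12\log f_w'(\pi(b^+))}\,\nu_w,\qquad
t(b)=-\tfrac12\log\phi_{b_1}'(\pi(Tb^+))>0.
\]
The chain rule gives $\tilde\nu_{Tb}=a_{t(b)}\tilde\nu_b$. So the finite measure
\[
\int\!\!\int_0^{t(b)}a_t\tilde\nu_b\,dt\,dm(b)
\]
is invariant under both $\{a_t\}$ and $U$. By Theorem \ref{thm:EM}, it is a countable combination of affine measures. These are $U$-ergodic, so by uniqueness of the ergodic decomposition almost every $a_t\tilde\nu_b$ is a combination of them. Thus $\nu_w$ is such a combination, and in particular it is $G$-invariant. Then $\nu_{wi}=\nu_w$, and $\nu_w$ is constant by ergodicity of $m$.
\end{proof}

For (ii) we must show that trajectories do not accumulate on smaller orbit closures. In \cite{CE} this is done with the Margulis functions of \cite{EMM}, which are adapted to Lebesgue measure. We use a direct drift estimate instead.

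Fix an affine invariant submanifold $\NN$ that is not a whole component of $\HH$. Put $\psi(z)=-\log\operatorname{dist}(z,\R_+\NN)$. For $z\notin\NN$ in the component of $\NN$, define
\[
\Gamma_k(w,z)=\sum_{|v|=k}m_w[v]\,\big(\psi(g(w,v)z)-\psi(z)\big).
\]
By \eqref{eq:lip}, each difference in this sum is at most $Ck$ in absolute value. Let $\bar\Gamma_k$ be the upper semicontinuous envelope of $\Gamma_k$, which is also defined on $\WW\times\NN$.

\begin{lem}\label{lem:drift}
For some $k$, we have $\int\bar\Gamma_k\,d(m^-\otimes\nu_\NN)<0$.
\end{lem}

\begin{proof}
Near $\nu_\NN$-a.e.\ point $z$, the cone $\R_+\NN$ is a single subspace $V\times V$ in period coordinates. This property is $G$-invariant. Close to such a point, the distance to the cone is asymptotic to the quotient norm of the displacement $\eta=(\eta_1,\eta_2)\in(\R^d/V)^2$. Hence
\[
\bar\Gamma_k(w,z)\le\sup_{\eta\ne0}\int\log\frac{\|\eta\|}{\|g(w,b_1^k)_*\eta\|}\,dm_w(b),
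\]
and the integrand is at most $Ck$ in absolute value.

Apply Lemma \ref{lem:exp} to the stationary measure $m^-\otimes\nu_\NN$. Since $X_0^*\in V$, the smallest exponent on $\R^d/V$ is $-\chi+\epsilon$, where $\epsilon=\epsilon(w,z,b)>0$ almost surely. The first component of $g(w,b_1^k)_*\eta$ is
\[
e^{\tau(w,b_1^k)}A_k\cdots A_1(\eta_1+\beta_k\eta_2),\qquad\beta_k=\beta(w,b_1^k).
\]
Its norm is at least $e^{\epsilon k-o(k)}\|\eta_1+\beta_k\eta_2\|$, uniformly in $\eta$.

The inequality $\|\eta_1+\beta_k\eta_2\|<e^{-\sqrt k}\|\eta\|$ confines $\beta_k$ to an interval of length $O(e^{-\sqrt k})$. Since $\beta_k$ is exponentially close to a variable with law $\lambda_w$, this event has probability $o(1)$, uniformly in $\eta$, by \eqref{eq:decay}. Therefore, for almost every $(w,z)$,
\[
\limsup_k\tfrac1k\bar\Gamma_k(w,z)\le-\int\epsilon\,dm_w<0.
\]
Fatou's lemma completes the proof.
\end{proof}

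\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $\MM=\overline{Gx}$. By Lemma \ref{lem:rec} and part (i), almost surely the empirical measures are tight, and each limit point has the form
\[
\nu=m^-\otimes\sum_{\NN\subseteq\MM}c_\NN\nu_\NN.
\]
Fix $\NN\subsetneq\MM$, and take $\psi$ and $k$ as above. The trajectory never meets $\NN$, since $x\notin\NN$. For $R\in\mathbb N$, put $\psi_R=\max(\psi,R)$. This function is bounded below, so by telescoping
\[
\liminf_{N\to\infty}\frac1N\sum_{n<N}\big(\psi_R(z_{n+k})-\psi_R(z_n)\big)\ge0.
\]
The summands are bounded by $Ck$. By the law of large numbers, we may almost surely replace them by their conditional expectations given $b_1^n$. These are at most $\Xi_R(w_n,z_n)$, where
\[
\Xi_R=\bar\Gamma_k\,1_{\{\psi>R+Ck\}}+Ck\,1_{\{|\psi-R|\le Ck\}}.
\]
The function $\Xi_R$ is bounded and upper semicontinuous, so $\int\Xi_R\,d\nu\ge0$. Letting $R\to\infty$, we get
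\begin{equation}\label{eq:nonneg}
\int_{\WW\times\NN}\bar\Gamma_k\,d\nu\ge0.
\end{equation}
Almost surely this holds for all limit points $\nu$ and all of the countably many $\NN\subsetneq\MM$.

Suppose that $c_\NN>0$ for some $\NN\subsetneq\MM$, and choose such an $\NN$ of least dimension. By ergodicity, another affine measure can charge $\NN$ only if its support is a smaller submanifold of $\NN$. So the restriction of $\nu$ to $\WW\times\NN$ is $c_\NN\,m^-\otimes\nu_\NN$. Then \eqref{eq:nonneg} contradicts Lemma \ref{lem:drift}. Hence $\nu=m^-\otimes\nu_\MM$.
\end{proof}

\part{Generic directions in Cantor sets}

\section{Main results -- Gibbs measures and doubling measures}

Let $\Phi$, $K$, $m$ and $h$ be as in \S\ref{sec:main}, and suppose that $\Phi$ is not projective.

\begin{thm}\label{thm:gibbs}
For every $x\in\HH$ and $\pi_*m$-a.e.\ $s$, the surface $u_{h(s)}x$ is generic.
\end{thm}

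A weaker conclusion holds for many more measures. It is the counterpart of the theorem on doubling measures in \cite{SW}, and our proof follows the same idea.

\begin{thm}\label{thm:doubling}
Let $\mu$ be a doubling measure with support $K$. For every $x\in\HH$ and $\mu$-a.e.\ $s$, the geodesic ray $(a_tu_{h(s)}x)_{t\ge0}$ is unbounded.
\end{thm}

The following examples show how widely the hypothesis holds.

\begin{example}
For $0<\vre<1/9$, let
\[
\phi_0(s)=\frac s3,\qquad\phi_1(s)=\frac{s+2}3+\vre(s-1)^3.
\]
With $w=\cdots000$, we have $\Sch f_w=0$ and $\Sch f_{w1}(1)=\Sch\phi_1(1)=18\vre$. By Lemma \ref{lem:proj}, these perturbations of the middle thirds system are not projective.
\end{example}

\begin{example}
Non-projective systems form a $C^3$-open set, because $\Sch f_w(\pi(b))$ depends continuously on $\Phi$. They are also dense. Let $0,1$ be two letters, let $s$ be the fixed point of $\phi_0$, and let $w=\cdots000$. Then $f_w$ depends only on $\phi_0$, and
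\[
\Sch f_{w1}(s)=\Sch f_w(\phi_1(s))\,\phi_1'(s)^2+\Sch\phi_1(s).
\]
An arbitrarily small change of $\phi_1'''(s)$, keeping the lower derivatives at $s$ fixed, makes this differ from $\Sch f_w(s)$.
\end{example}

\begin{example}
Suppose that the $\phi_i$ are real analytic. For infinite $w$, the map $f_w$ is then analytic, since the normalized compositions converge on a complex neighborhood of $[0,1]$. If $\Phi$ is projective, the proof of Lemma \ref{lem:proj} shows that $f_w\circ\phi_i\circ f_w^{-1}$ has zero Schwarzian derivative on an infinite compact set. It is therefore a M\"obius map. So the theorems apply to every analytic system that is not analytically conjugate to a M\"obius system.
\end{example}

\section{From the random walk to the geodesic flow}

Start the walk at $(\varnothing,x)$, where $\varnothing$ is the empty word, so that $f_\varnothing=h$ and $m_\varnothing=m$. Put $s=\pi(b)$ and $\tau_n=\tau(\varnothing,b_1^n)$. By \eqref{eq:zoom},
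\begin{equation}\label{eq:track}
a_{\tau_n}u_{h(s)}x=u_{f_{w_n}(\pi(T^nb))}\,z_n.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:gibbs}]
Let $\MM=\overline{Gx}$ and $\varphi\in C_c(\HH)$. Define
\[
\tilde\varphi(w,z,b)=\int_0^{\tau(w,b_1)}\varphi\big(a_tu_{f_w(\pi(b))}z\big)\,dt.
\]
This function is continuous and compactly supported. By \eqref{eq:track},
\[
\int_0^{\tau_N}\varphi(a_tu_{h(s)}x)\,dt=\sum_{n<N}\tilde\varphi(w_n,z_n,T^nb).
\]
Apply \eqref{eq:breiman} and Theorem \ref{thm:main}(ii), and use the $G$-invariance of $\nu_\MM$. Almost surely, the right side divided by $N$ converges to
\[
\Big(\int\!\!\int\tau(w,b_1)\,dm_w(b)\,dm^-(w)\Big)\int\varphi\,d\nu_\MM=\chi\int\varphi\,d\nu_\MM.
\]
Since $\tau_N/N\to\chi$ and the increments of $\tau_N$ are bounded, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:directions}]
The Hausdorff measure of $K$ in its dimension is equivalent to the Gibbs measure of a H\"older potential, namely $\dim K\cdot\log\phi_{b_1}'(\pi(Tb))$. So we may assume that $\mu=\pi_*m$. Taking $h$ to be the identity gives the statement for $u_\theta x$. For $\theta\in[0,1]$ we have
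\[
r_\theta=\begin{pmatrix}1&0\\-\tan\theta&1\end{pmatrix}a_{\log\cos\theta}\,u_{\tan\theta},
\]
and conjugation by $a_t$ contracts the first factor to the identity. So $r_\theta x$ is generic if $u_{\tan\theta}x$ is. Now take $h=\tan$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:doubling}]
By \eqref{eq:track}, it suffices to show that for each compact $\mathcal K\subset\HH$, the set of $s=\pi(b)$ for which all $z_n$ lie in $\mathcal K$ is $\mu$-null.

No $G$-orbit in $\HH$ is bounded. So by Theorem \ref{thm:main}(ii), from every point of $\WW\times\mathcal K$ some finite word leads out of $\mathcal K$. By compactness, its length can be bounded by a constant $k$. Since $\mu$ is doubling with support $K$, and the images of the $\phi_i$ are disjoint, each cylinder carries at least a fixed proportion $c$ of the measure of its parent. The set in question therefore has measure at most $(1-c^k)^j\mu(K)$ for every $j$.
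\end{proof}

\begin{thebibliography}{99}
\bibitem{AGY} A. Avila, S. Gou\"ezel and J.-C. Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES 104 (2006).
\bibitem{BPS} L. Barreira, Ya. Pesin and J. Schmeling, \emph{Dimension and product structure of hyperbolic measures}, Ann. of Math. 149 (1999).
\bibitem{BHZ} T. B\'enard, W. He and H. Zhang, \emph{Khintchine dichotomy for self-similar measures}, arXiv:2409.08061.
\bibitem{BQ} Y. Benoist and J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011).
\bibitem{Bo} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.
\bibitem{BEFRH} A. Brown, A. Eskin, S. Filip and F. Rodriguez Hertz, \emph{Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method}, arXiv:2502.14042.
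\bibitem{BRH} A. Brown and F. Rodriguez Hertz, \emph{Measure rigidity for random dynamics on surfaces and related skew products}, J. Amer. Math. Soc. 30 (2017).
\bibitem{CE} J. Chaika and A. Eskin, \emph{Every flat surface is Birkhoff and Oseledets generic in almost every direction}, J. Mod. Dyn. 9 (2015).
\bibitem{EM} A. Eskin and M. Mirzakhani, \emph{Invariant and stationary measures for the $\mathrm{SL}(2,\R)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018).
\bibitem{EMM} A. Eskin, M. Mirzakhani and A. Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\R)$ action on moduli space}, Ann. of Math. 182 (2015).
\bibitem{Fo} G. Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002).
\bibitem{Ho} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014).
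\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Equidistribution from fractal measures}, Invent. Math. 202 (2015).
\bibitem{KLR} A. Kagan, Yu. Linnik and C. R. Rao, \emph{Characterization problems in mathematical statistics}, Wiley, 1973.
\bibitem{Le} F. Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, in Lecture Notes in Math. 1186, Springer, 1986.
\bibitem{MS} H. Masur and J. Smillie, \emph{Hausdorff dimension of sets of nonergodic measured foliations}, Ann. of Math. 134 (1991).
\bibitem{MW} Y. Minsky and B. Weiss, \emph{Cohomology classes represented by measured foliations, and Mahler's question for interval exchanges}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014); arXiv:1102.4719.
\bibitem{Sh} L. Shao, \emph{Khintchine dichotomy for images of self-similar measures and almost random walks}, arXiv:2610.13099.
\bibitem{SW} D. Simmons and B. Weiss, \emph{Random walks on homogeneous spaces and Diophantine approximation on fractals}, Invent. Math. 216 (2019).
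\bibitem{Su} D. Sullivan, \emph{Differentiable structures on fractal-like sets, determined by intrinsic scaling functions on dual Cantor sets}, Proc. Sympos. Pure Math. 48 (1988).
\bibitem{Ve} W. Veech, \emph{Measures supported on the set of uniquely ergodic directions of an arbitrary holomorphic 1-form}, Ergodic Theory Dynam. Systems 19 (1999).
\end{thebibliography}

\end{document}
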